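\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hspace*{\fill}\mbox{$\Box$}\medskip}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\eps}{\varepsilon}
\def\Proof{\noindent{\bf Proof:\ \ }}

\begin{document}

\title{Worst-Case Gaps Are Hard to Beat:\\ Bin Packing and the Discrepancy of Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gap(n)$ be the largest additive integrality gap of the Gilmore--Gomory relaxation on Bin Packing instances with $n$ items. We show that this relaxation is an essentially optimal efficient estimate of the number of bins, whatever the true order of $\gap(n)$ may be. Namely, there is a constant $c>0$ such that no polynomial-time algorithm has additive error $c\cdot\gap(n^c)$, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$. The proof converts an arbitrary integrality gap instance into a reduction from 3-SAT. By the same method, it is NP-hard to distinguish three permutations of discrepancy at most $2$ from three permutations of discrepancy $\Omega(\log n)$. Both bounds are best possible.
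\end{abstract}

\section{Introduction}

How accurately can the optimum of a Bin Packing instance with $n$ items be estimated in polynomial time? Solving the Gilmore--Gomory linear program gives additive error $\gap(n)+1$, where $\gap(n)$ is its worst additive integrality gap. It is conceivable that a stronger relaxation, or a method that uses no relaxation, does much better.

We show that this does not happen. Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, no polynomial-time algorithm has error $c\cdot\gap(n^c)$, for an absolute constant $c>0$. Thus the additive approximability of the Bin Packing optimum and the integrality gap of its relaxation are the same question, up to a constant factor and a polynomial change in $n$. We do not determine $\gap(n)$ itself, and our reduction uses no information about the instances that attain it.

The method also applies to the discrepancy of permutations. For every $k\ge3$, it turns the worst-case discrepancy of $k$ permutations into a hardness gap. For $k=3$ the reduction is explicit, and it shows that it is NP-hard to tell discrepancy at most $2$ from discrepancy $\Omega(\log n)$.

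\subsection{Background}

Karmarkar and Karp~\cite{KK} solved the Gilmore--Gomory relaxation~\cite{GG} to within an additive $1$ in polynomial time, and proved $\gap(n)=O(\log^2n)$. Hoberg and Rothvoss~\cite{HR} improved this to $O(\log n)$. Eisenbrand, P\'alv\"olgyi and Rothvo{\ss}~\cite{EPR} bounded the gap for items larger than $1/4$ in terms of the discrepancy of three permutations, which Beck had conjectured to be bounded. Newman and Nikolov~\cite{NN} disproved that conjecture with an $\Omega(\log n)$ lower bound; see also~\cite{NNN}.

A recent preprint of OpenAI~\cite{OAI} shows that $\gap(n)$ is unbounded and that every constant additive error is NP-hard. Doron-Arad~\cite{DA} obtained the bound $\Omega(\log^*n)$ in both statements, and showed that instances with three items per bin have the largest gaps, up to constant factors. See~\cite{Slot} for further work on the gap. The hardness proofs in~\cite{OAI,DA} rest on one particular construction. Ours applies to every lower bound on the gap. In this respect it resembles Raghavendra's theorem~\cite{Rag}, which converts semidefinite integrality gaps for constraint satisfaction problems into Unique Games hardness. We need neither the Unique Games Conjecture nor the PCP theorem.

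For $k$ permutations, Bohus~\cite{Boh} gave an efficient algorithm achieving discrepancy $O(k\log n)$. The worst case as a function of $n$ and $k$ is posed as a problem by Bansal and Nikolov~\cite{BN}. For general systems of $O(n)$ sets on $n$ elements, Charikar, Newman and Nikolov~\cite{CNN} showed that it is NP-hard to tell discrepancy $0$ from $\Omega(\sqrt n)$. Our results on permutations are analogues of theirs, and also start from a set splitting problem.

Three further ingredients come from earlier work. Lemmas~\ref{bptests} and~\ref{permtests} adapt the halving argument of Lov\'asz, Spencer and Vesztergombi~\cite{LSV}. Lemma~\ref{nntest} is the induction of~\cite{NN}, run with real weights. The encoding of a bin as a path of three-item bins, and the counting of bins of unintended types, appear in~\cite{DA}.

\subsection{Basic Definitions and Notation}

A Bin Packing instance $I$ is a finite multiset of rational sizes in $(0,1]$, written in binary, and $\OPT(I)$ is the least number of unit bins that hold it. A \emph{pattern} is a multiset of sizes occurring in $I$ with sum at most $1$. The value $\LP(I)$ is the least total weight of a nonnegative combination of patterns that contains each size at least as often as $I$ does. We let $\gap(n)$ be the supremum of $\OPT(I)-\LP(I)$ over instances with at most $n$ items. Clearly $\gap(n)\le n$. We will sometimes scale the sizes and the bin capacity to integers.

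Fix sizes $s_1>\dots>s_m>0$, where $s_1$ is the bin capacity. The \emph{profile} of an instance $I$ is the vector $F_I$, where $F_I(i)$ is the number of items of size at least $s_i$. For $F\in\mathbb R^m$ let
$$\opt(F)=\min\{\OPT(I): F_I\ge F\}.$$
Rounding sizes down shows that the minimum is attained by an instance that uses only the sizes $s_i$. Every such instance has $\opt(F_I)=\OPT(I)$. The function $\opt$ is monotone and subadditive. Adding $d$ items of size $s_1$ gives
\begin{equation}\label{shift}
\opt(F)\le\opt(F-d\mathbf 1)+d\qquad\text{for every integer }d\ge0 .
\end{equation}

For a real function $\chi$ and a set or sequence $S$, we write $\chi(S)=\sum_{e\in S}\chi(e)$. The \emph{discrepancy} of a family of permutations is the minimum, over colorings $\chi$ with values $\pm1$, of the largest $|\chi(S)|$ over all prefixes $S$. Its maximum over $k$ permutations of at most $n$ elements is $\disc_k(n)$. Throughout, $n\ge2$.

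\section{Constructions}

In both reductions, a good solution will assign to each Boolean variable a real number, which describes a mixture of the two truth values. A \emph{test} is a gadget that is cheap for either truth value, but expensive for some mixture. We first extract enough tests from a worst-case instance to exclude a whole interval of mixtures.

\subsection{Tests}

\begin{lemma}\label{bptests}
For every $n$ there are integer sizes $C=s_1>\dots>s_m\ge C/n$, with $m\le n+1$ and $\log C\le n^{O(1)}$, and a list of $2n^2+1$ pairs $(I^0,I^1)$ of instances using these sizes, with the following properties. Every instance in the list fits in $n$ bins of capacity $C$. For every $p\in[1/4,3/4]$, some pair satisfies
$$\opt\bigl((1-p)F_{I^0}+pF_{I^1}\bigr)\ \ge\ n+\gap(n)/4-4 .$$
\end{lemma}

\Proof Take an instance with at most $n$ items and gap at least $\gap(n)-1$, and delete the items smaller than $1/n$. These fit in one bin, so the remaining instance $I$ has gap at least $\gap(n)-2$.

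We may assume that its sizes have polynomially many bits. Indeed, regard the distinct sizes and a number $\tau\in[0,1]$ as unknowns. Require that each size be at least $1/n$, that consecutive sizes decrease by at least $\tau$, that each pattern have sum at most $1$, and that each other multiset of at most $n+1$ sizes have sum at least $1+\tau$. A vertex maximizing $\tau$ has $\tau>0$ and polynomial bit length. It has the same patterns, so $\OPT$ and $\LP$ are unchanged. Now scale to integers, and add the capacity to the list of sizes if it is missing.

Let $P_1,\dots,P_t$, with $t\le n$, be the support of a basic optimal solution $x^*$ of the relaxation. For $x\ge0$ in $\mathbb R^t$ put
$$F_x=\sum_jx_jF_{P_j},\qquad |x|=\sum_jx_j,\qquad e(x)=\opt(F_x)-|x| ,$$
and let $\Gamma$ be the supremum of $e$ on $[0,1]^t$. Then $0\le\Gamma\le n$. By subadditivity, removing the integer part of $x^*$ does not decrease $e$. Hence $\Gamma\ge e(x^*)\ge\gap(n)-2$.

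Fix $x\in[0,1]^t$ with $e(x)\ge\Gamma-1$, and let $q\in[1/2,3/4]$. The intervals $[0,q]$ and $[1-q,1]$ cover $[0,1]$, so we can write
$$x=(1-q)x^0+qx^1,\qquad x^0\in\{0,1\}^t,\quad x^1\in[0,1]^t .$$
Let $I^0$ be the union of the patterns selected by $x^0$. It fits in $B^0=|x^0|\le n$ bins. Let $I^1$ be an instance using the sizes $s_i$ that attains $B^1=\opt(F_{x^1})\le n$. Note that $B^1\le|x^1|+\Gamma$. Put $\delta=n-(1-q)B^0-qB^1\ge0$. The mixture $F=(1-q)F_{I^0}+qF_{I^1}$ is at least $F_x$, so
$$\opt(F)\ \ge\ |x|+\Gamma-1\ \ge\ n-\delta+(1-q)\Gamma-1 .$$

Now add $n-B^b$ items of size $C$ to $I^b$, for $b=0,1$. Both instances still fit in $n$ bins, and the mixture becomes $F+\delta\mathbf1$. An instance with at least this profile has $\lfloor\delta\rfloor$ items that each fill a bin, and deleting them leaves a profile of at least $F$. Therefore $\opt(F+\delta\mathbf 1)\ge n+\Gamma/4-2$.

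For $q\in[1/4,1/2)$, exchange the two instances obtained for $1-q$. List one pair for each multiple $q$ of $1/(4n^2)$ in $[1/4,3/4]$. Each instance has at most $n^2$ items, so replacing $p$ by the nearest such $q$ changes each coordinate of the mixture by at most $1$. The lemma follows from~\eqref{shift}. \qed

For permutations, a test consists of $k$ permutations of a set $V$ and signs $\sigma:V\to\{-1,+1\}$. Its \emph{cost} at $p\in[-1,1]$ is
$$\min_{\chi:V\to\{-1,+1\}}\ \max_{S\text{ a prefix}}\ |\chi(S)-p\,\sigma(S)| .$$
The cost is even in $p$, is at most $|V|$, and vanishes at $p=\pm1$. A list of tests has \emph{strength} $h$ if, for every $p\in[-1/2,1/2]$, some test has cost at least $h$ at $p$.

\begin{lemma}\label{permtests}
For all $n$ and $k$ there is a list of $n+1$ tests, each on at most $n$ elements, of strength $\disc_k(n)/4-1$.
\end{lemma}

\Proof Let $A$ be the incidence matrix of the prefixes of a family attaining $\disc_k(n)$, and put $e(x)=\min_\chi\|A(\chi-x)\|_\infty$. Let $x$ maximize $e$ among vectors with entries in $[-1,1]$. Then $\Gamma=e(x)\ge e(0)=\disc_k(n)$.

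For $q\in[1/2,3/4]$ write $x=(1-q)\chi^0+qx^1$, where $\chi^0$ is a coloring and $x^1$ has entries in $[-1,1]$. Let $\chi^1$ attain $e(x^1)$, and put $y=(1-q)\chi^0+q\chi^1$. Then $\|A(x-y)\|_\infty\le q\Gamma$, so $e(y)\ge\Gamma/4$. On the set $V$ where $\chi^0$ and $\chi^1$ differ we have $y=(2q-1)\chi^1$, and elsewhere $y=\pm1$. So the permutations induced on $V$, with $\sigma=\chi^1$, have cost at least $\Gamma/4$ at $\pm(2q-1)$. The cost is $n$-Lipschitz in $p$, so it suffices to let $2q-1$ run over the multiples of $1/(2n)$ in $[0,1/2]$. \qed

For three permutations one explicit test is enough. The construction of~\cite{NN} splits $3^d$ elements into three equal blocks, orders them as $(1,2,3)$, $(3,1,2)$ and $(2,3,1)$ in the three permutations, and recurses inside each block. Index the elements accordingly by $\{1,2,3\}^d$. Let $\sigma(e)=-1$ if $e$ has an odd number of digits equal to $3$, and $\sigma(e)=+1$ otherwise.

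\begin{lemma}\label{nntest}
This test has cost at least $d/6$ at every $p\in[-1/2,1/2]$.
\end{lemma}

\Proof Put $y=\chi-p\sigma$. Every block of the recursion has odd size and $\sigma$-sum $\pm1$, so its $y$-sum has absolute value at least $1/2$. Negating $y$ if necessary, assume that its total sum is positive. For a block, let $\Phi$ be the sum, over the three induced permutations, of the largest $y$-sum of a possibly empty prefix. We claim that a block of size $3^j$ and sum $s$ has
$$\Phi\ge j/2+s+\min(s,0).$$
For $j=d$ this proves the lemma, and for $j=0$ it is clear.

For the inductive step, let $(a,b,c)$ be any cyclic rotation of the sums of the three sub-blocks. The sub-block with sum $b$ is preceded by sums $0$, $a$ and $a+c$ in the three permutations, in some order. Hence
$$\Phi\ \ge\ (j-1)/2+b+\min(b,0)+2a+c\ =\ (j-1)/2+s+a+\min(b,0).$$
If two of the sums are positive, rotate them to be $a$ and $b$. Then $a+\min(b,0)\ge1/2$. Otherwise two are negative, and we rotate them to be $b$ and $c$. Then $a+\min(b,0)=s-c\ge s+1/2$. The claim follows in both cases. \qed

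\subsection{The Bin Packing Instance}\label{sec:bp}

Let $\varphi$ be a formula with at most $n$ clauses of three literals each. For each variable $v$, add the clauses $v\vee v\vee\bar v$ and $v\vee\bar v\vee\bar v$, so that every literal occurs at least twice. Put $K=n^2$.

\paragraph{Cells, sites and lanes.}
A \emph{cell} consists of a variable $v$ and a pair $(I^0,I^1)$ from Lemma~\ref{bptests}. Number the cells $r=1,2,\dots$, and put $\lambda_r=4^rC$. For $b=0,1$, fix a packing of $I^b$ into $n$ bins, and pad each bin with zeros to a list of exactly $n$ sizes. Each list has $n-1$ nonempty proper prefixes. Let $N_r$ be the multiset of the $2n(n-1)$ sums of these prefixes, taken over both packings.

A \emph{site} is a pair $(r,i)$ with $1\le i\le m$. Number the sites $u=1,\dots,U$. Each site has $K$ \emph{lanes}. Lane $j$ of $(r,i)$ is \emph{open in state $b$} if $j>F_{I^b}(i)$, and is \emph{closed} in that state otherwise. A lane open only in state $1$ is \emph{controlled} by the literal $v$, and a lane open only in state $0$ is controlled by $\bar v$.

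\paragraph{Wires.}
For each literal, build a full binary tree whose leaves are its occurrences in clauses and the lanes it controls. Its internal nodes are \emph{splitters}, and its edges are \emph{wires}, directed away from the root. For each variable $v$, one more wire joins the roots for $v$ and $\bar v$, and is the input of both. Splitters and clauses are called \emph{gates}, so each gate meets three wires. A controlled lane meets one wire, at its \emph{outlet}.

Number the wires $w=1,\dots,Q$, and give wire $w$ the label $\Lambda_w=w+4Q^2w^2+16Q^4w^3$. A sum of three labels determines the first three power sums of the three indices, and hence their multiset. Put
$$E=n(\Lambda_Q+1),\qquad E'=E+2U(K+n),\qquad M=16\bigl(K(Q+1)E+E'\bigr),\qquad \eps_u=(2M)^{-u}.$$
A wire entering a clause has weight $\omega_w=\eps_1$. A wire entering an outlet at site $u$ has weight $\eps_u$. The weight of any other wire is the total weight of the outputs of the one or two splitters that it enters. The \emph{allowance} $\kappa$ of a splitter is the weight of its input, and that of a clause is $2\eps_1$. Since $M\ge Q$, all allowances are at most $1$.

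\paragraph{Items.}
Each item has one of eight classes and a rational \emph{value}. In the table, a lane or outlet belongs to the site $u=(r,i)$.
\begin{center}\small
\begin{tabular}{lll}
Class & Items & Value\\\hline
$X$ (start) & per cell: one for each $x\in N_r$, and $n$ with $x=0$ & $\lambda_r+x$\\
$Y$ (end) & per cell: one for each $y\in N_r$, and $n$ with $y=C$ & $-2\lambda_r-y$\\
$Z$ (blank) & $2K-n$ per cell & $\lambda_r$\\
$Z$ (parcel) & per lane: one for each index $h=0,\dots,M-1$ & $\lambda_r+s_i-h\eps_u$\\
$W$ (locker) & per lane: one for each index $h=1,\dots,M$ & $-\lambda_r-s_i+(h-2)\eps_u$\\
$T$ (light token) & $M$ per lane that is open in some state & $\eps_u$\\
$T$ (heavy token) & $M$ per lane that is closed in some state & $2\eps_u$\\
$S$ (light signal) & $M$ per wire $w$ & $2\Lambda_w$\\
$S$ (heavy signal) & $M$ per wire $w$ & $2\Lambda_w+\omega_w$\\
$G$ & $M$ per gate, with wires $w,w',w''$ & $-2(\Lambda_w+\Lambda_{w'}+\Lambda_{w''})-\kappa$\\
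$H$ & $M$ per outlet, with wire $w$ & $-2\Lambda_w-2\eps_u$
\end{tabular}
\end{center}

A bin is \emph{regular} if its classes are $XYZ$, $ZWT$, $GSSS$ or $HST$. Choose base sizes $\beta_Y,\beta_Z,\beta_T$ near $1/3$ and $\beta_S$ near $1/4$. Define $\beta_X,\beta_W,\beta_G,\beta_H$ so that regular bins have base sum $1$. All eight numbers then lie in $(1/5,1/2)$. A multiset with class counts $n_X,n_Y,\dots$ has base sum
\begin{align*}
(n_X+n_W+n_G+n_H)&+\beta_Y(n_Y-n_X)+\beta_Z(n_Z-n_X-n_W)\\
&+\beta_T(n_T-n_W-n_H)+\beta_S(n_S-3n_G-n_H).
\end{align*}
This is identically $1$ only for regular bins. So we can fix rational base sizes and an absolute constant $\gamma>0$ such that every other multiset of at most four classes has base sum at distance at least $\gamma$ from $1$. For the set of all items, the last four brackets vanish. Its base sum is therefore the number $B$ of items in the classes $X,W,G,H$.

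The size of an item is its base size plus $\eta$ times its value. Here $\eta>0$ is so small that all sizes stay in $(1/5,1/2)$, and the absolute perturbations sum to less than $\gamma$. Call this instance $J$. A regular bin is feasible exactly when its values have sum at most $0$. Any other feasible bin has at most four items and base sum at most $1-\gamma$. The number of items and all bit lengths are polynomial in $n$.

To illustrate the role of the tokens, consider a parcel of index $h$ and a locker of index $h'$ at the same site $u$. With a token of value $\tau$, they fit if and only if
\begin{equation}\label{locker}
(h'-h-2)\eps_u+\tau\le0 .
\end{equation}
With $M$ light tokens a lane can store all its parcels. With heavy tokens its largest parcel is left over. For $M=3$ the two arrangements are:
\begin{center}
\begin{tabular}{l|ccc|cccc}
 & \multicolumn{3}{c|}{light tokens} & \multicolumn{4}{c}{heavy tokens}\\\hline
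parcel & 0&1&2 & 0&1&2&--\\
locker & 1&2&3 & --&1&2&3
\end{tabular}
\end{center}

\subsection{The Permutations}\label{sec:perm}

An instance of \emph{splitting} is a list of $4$-tuples of variables. It is satisfiable if the variables can be given values $\pm1$ so that every tuple has sum $0$. Deciding this is NP-complete, by Schaefer's theorem~\cite{Sch}. Fix an instance with at most $n$ tuples, an integer $k\ge3$, and a list of at most $n+1$ tests, each with $k$ permutations of at most $n$ elements.

Every element we create carries a literal, $v$ or $-v$. For sequences $a$ and $b$ of equal length, let $a\bowtie b$ be the sequence $a_1b_1a_2b_2\cdots$. We build $k$ permutations by placing such sequences in them as intervals.

\paragraph{Rulers.}
Put $\rho=100n$. A \emph{ruler} for a literal $\ell$ has \emph{marks} $z_1,\dots,z_\rho$ and blocks $a^0,\dots,a^\rho$ of $L$ elements each, all carrying $\ell$. It also has a sequence $b$ carrying $-\ell$, made of blocks $b^0,\dots,b^\rho$ of $L$ elements each, followed by $\rho$ further elements. The number $L$ is fixed below. The ruler supplies three sequences:
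\begin{align}
(a^0z_1a^1z_2\cdots z_\rho a^\rho)&\bowtie b,\label{w1}\\
(a^0a^1\cdots a^\rho)&\bowtie(b^0b^1\cdots b^\rho),\label{w2}\\
(a^1\cdots a^\rho)&\bowtie(b^0\cdots b^{\rho-1}).\label{w3}
\end{align}
Each ruler \emph{serves} one permutation $j$. Sequences \eqref{w1}, \eqref{w2} and \eqref{w3} go into permutations $1,2,3$ respectively, except that they go into $2,1,3$ when $j=1$. Thus the marks are still unplaced in permutation $j$.

\paragraph{Tests and tuples.}
For each literal $\ell$ and each test, make a copy of the ground set of the test, in which $e$ carries $\sigma(e)\ell$. For each $j\le k$, make new rulers for $\ell$ and $-\ell$ that serve $j$. Place the copy in permutation $j$, in the order of the $j$th permutation of the test. Follow each of its elements by the first unused mark of these two rulers that carries the opposite literal.

For each tuple $(v_1,\dots,v_4)$, make new rulers for $v_1,\dots,v_4$ that serve permutation $3$. Place their four first marks there, then their four second marks, and so on. Do the same for $-v_1,\dots,-v_4$.

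\paragraph{Links.}
Order the rulers of each literal. In permutation $3$, place $b^\rho\bowtie a^0$ for each two consecutive rulers, taking $b^\rho$ from the earlier one and $a^0$ from the later one. Also place there the interleaving of the blocks $a^0$ of the first rulers for $v$ and $-v$, for every variable $v$. None of these blocks was used in~\eqref{w3}.

Let $R$ be the total number of blocks in all rulers, and set $L=2\rho(nR+\rho)$. The number of elements is $(kn)^{O(1)}$. Equally many elements carry $v$ and $-v$, and the same holds among those already placed in any one permutation. So we can complete each permutation with consecutive pairs that carry opposite literals. Call the resulting family $\Pi$.

\section{Main Theorems}

\begin{theorem}\label{main}
There are constants $c>0$ and $a\ge1$ and a polynomial-time algorithm with the following property. For every $n$ there is an advice string of length at most $n^a$. Given this string and a 3-CNF formula $\varphi$ with at most $n$ clauses, the algorithm outputs an integer $B$ and a Bin Packing instance $J$ with between $n$ and $n^a$ items, all larger than $1/5$, such that
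\begin{align*}
\varphi\text{ is satisfiable}&\ \Longrightarrow\ \OPT(J)=B,\\
\varphi\text{ is unsatisfiable}&\ \Longrightarrow\ \OPT(J)\ge B+c\,(\gap(n)-20).
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
There is a constant $c'>0$ with the following property. Suppose a polynomial-time algorithm estimates $\OPT$ within additive error $e(N)$ on instances with $N$ items.
\begin{itemize}
\item[(i)] If $e(N)\le c'\gap(N^{c'})$ for all large $N$, then $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\item[(ii)] If $e(N)\le c'\gap(N)$ for all large $N$, then 3-SAT with at most $n$ clauses has polynomial-size circuits for infinitely many $n$.
\end{itemize}
\end{corollary}

\begin{theorem}\label{three}
For some constant $c>0$, it is NP-hard to distinguish three permutations of $N$ elements with discrepancy at most $2$ from three permutations with discrepancy at least $c\log N$.
\end{theorem}

The order $\log N$ is optimal by the bound of Bohus. The constant $2$ is optimal unless $\mathrm P=\mathrm{NP}$. Indeed, discrepancy at most $1$ means that positions $2i-1$ and $2i$ of each permutation get opposite colors, which is a bipartiteness condition.

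\begin{theorem}\label{kperm}
For all $n$ and $k\ge3$, given advice of length $(kn)^{O(1)}$, a splitting instance with at most $n$ tuples can be mapped in time $(kn)^{O(1)}$ to $k$ permutations. Their discrepancy is at most $2$ if the instance is satisfiable, and at least $\disc_k(n)/40-1$ otherwise.
\end{theorem}

\section{Proof of Theorem \ref{main}}

A few extra bins can disturb polynomially many bins of $J$, which is far more than $\gap(n)$. The key idea is that this does not matter for the wires and tokens. Keeping one parcel out of a test takes $M$ light tokens, and $M$ exceeds all such errors. The scales $\eps_u$ prevent sites from trading many tokens. So the wires prescribe to each cell a \emph{real-valued} profile, with error at most $1$. Inside a cell, the number of disturbed bins is only proportional to the number of extra bins. The next lemma makes this precise.

\begin{lemma}\label{decode}
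Consider a packing of $J$ in which $D\le n$ items lie outside regular bins. Then there are numbers $p_\ell\in[0,1]$, one per literal, with $p_{\bar v}=1-p_v$, such that:
\begin{itemize}
\item[(a)] the numbers of the three literals of each clause have sum greater than $3/4$;
\item[(b)] each cell $(v,I^0,I^1)$ has $\opt\bigl((1-p_v)F_{I^0}+p_vF_{I^1}\bigr)\le n+4D+1$.
\end{itemize}
\end{lemma}

We first deduce the theorem and its corollary. The advice is the list of Lemma~\ref{bptests}, together with the packings of its instances. Every feasible bin has base sum at most $1$, so $\OPT(J)\ge B$.

\subsubsection*{Satisfiable Formulas}

Fix a satisfying assignment. We pack $J$ into regular bins, necessarily $B$ of them.

In the tree of a true literal, each wire gives its light signals to the gate or outlet it enters, and its heavy signals to the splitter it leaves. In the tree of a false literal it does the opposite. The wire between two roots gives its light signals to the true literal and its heavy signals to the false one. Each splitter then sees a light input with heavy outputs, or a heavy input with light outputs. Each clause sees at most two heavy signals. So all these $GSSS$ bins are feasible. The outlet of a true literal takes the heavy tokens of its lane, and the outlet of a false literal takes the light ones.

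Consider a cell whose variable has truth value $b$, and put $F=F_{I^b}$. Each lane open in state $b$ now has $M$ light tokens, and stores parcel $h$ in locker $h+1$. Each closed lane has $M$ heavy tokens, and stores parcel $h$ in locker $h$ for $1\le h<M$. This leaves its parcel $0$, its locker $M$ and one heavy token.

For $j\le F(m)$, lane $j$ is closed at the sites $(r,i)$ with $i_j\le i\le m$, where $i_j$ is the least $i$ with $F(i)\ge j$. For $i_j\le i<m$, put the leftover parcel of $(r,i+1)$ with the leftover locker and token of $(r,i)$. Put a blank with the leftover locker and token of $(r,m)$. These bins are feasible, because $M\eps_u\le1/2$ and the $s_i$ are distinct positive integers.

The remaining parcels have values $\lambda_r+s_{i_j}$, so they represent exactly the items of $I^b$. Represent its padding zeros by blanks. A bin of the fixed packing of $I^b$ gives a sequence $0,x_1,\dots,x_{n-1},C$, where the $x_t$ are its prefix sums. Pack its $t$th item with the start and the end given by the $t$th consecutive pair of this sequence. Finally, for each prefix sum $x$ of the other packing, pack the start $x$ and the end $x$ with a blank. In all we have used $F(m)+(K-F(m))+n(n-1)=2K-n$ blanks, so every item is packed.

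\subsubsection*{Unsatisfiable Formulas}

Consider a packing into $B+g$ bins. Summing base sizes shows that at most $g/\gamma$ bins are not regular, so $D\le4g/\gamma$. Suppose that $\gap(n)>16D+20$. Then $D\le n$, and Lemma~\ref{decode} applies. By part (b) and Lemma~\ref{bptests}, no $p_v$ lies in $[1/4,3/4]$. By part (a), every clause has a literal with $p_\ell>1/4$, and hence with $p_\ell>3/4$. Making these literals true is consistent and satisfies $\varphi$. So for unsatisfiable $\varphi$ we have $\gap(n)\le64g/\gamma+20$. This proves Theorem~\ref{main} with $c=\gamma/64$. \qed

\noindent{\bf Proof of Corollary~\ref{cor}:\ \ }
The function $\gap$ is nondecreasing, unbounded~\cite{OAI} and $O(\log n)$~\cite{HR}. For large $n$, an estimate of $\OPT(J)$ within $(c/4)\gap(n)$ therefore decides $\varphi$. This proves (i) for $c'\le\min(c/4,1/a)$. For (ii), infinitely many $n$ satisfy $\gap(n^a)\le2a\gap(n)$. Otherwise $\gap(n^{a^j})\ge(2a)^j$ would hold for some $n$ and all $j$, contrary to the logarithmic upper bound. For these $n$ the same argument works with $c'\le c/(8a)$. \qed

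\subsection{Proof of Lemma \ref{decode}}

\subsubsection*{Step 1: The Wires}

Give each signal the label of its wire. Give each item of class $G$ or $H$ minus the sum of the labels of its wires, and give all other items label $0$. The labels of all items sum to $0$. A feasible regular bin has label sum at most $0$, since otherwise its values would have sum at least $2-1>0$. Hence at most $D\Lambda_Q$ regular bins have nonzero label sum.

Call a bin $GSSS$ or $HST$ \emph{proper} if its label sum is $0$. Such a bin contains one signal from each wire of its gate or outlet. Every gate and every outlet has at least $M-E$ proper bins.

For a wire $w$ entering a gate or outlet, let $L_w$ be the number of its light signals in the proper bins there. The wire between the roots for $v$ and $\bar v$ has two such counts, with sum at most $M$. Define $p_v$ so that the count at the root for $v$ is $p_vM$. The other count is then at most $p_{\bar v}M$.

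A splitter with input $w$ has at least $M-E-L_w$ proper bins with a heavy input signal. In these bins both output signals are light. So each output $w'$ has $L_{w'}\le L_w+E$. It follows that every wire in the tree of $\ell$ satisfies
\begin{equation}\label{light}
L_w\le p_\ell M+QE .
\end{equation}
Each proper bin of a clause contains a light signal. The three numbers $p_\ell$ of the clause therefore have sum at least $1-(3Q+1)E/M>3/4$. This proves (a).

\subsubsection*{Step 2: The Cells}

Call a bin $XYZ$ or $ZWT$ \emph{local} if all its items, other than the token, belong to one cell. By the growth of $\lambda_r$, the $X$ and $Z$ items of a feasible regular bin come from cells numbered at most the cell of its $Y$ or $W$ item.

Fix $r$. The cells numbered at least $r$ have as many $Z$ items as they have $Y$ and $W$ items together. All but $D$ of these $Z$ items lie in regular bins, necessarily with $Y$ or $W$ items of those cells. Hence all but at most $D$ of the $Y$ and $W$ items of cell $r$ lie in a regular bin with a $Z$ item from a cell numbered at least $r$. That cell must be $r$ itself. In the same way, all but at most $D$ of the $Y$ items of cell $r$ lie in a regular bin with an $X$ item of cell $r$.

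Thus at most $2D$ of the $Y$ and $W$ items of a cell lie outside local bins. By counting, the same holds for its $Z$ items.

\subsubsection*{Step 3: The Tokens}

A parcel of site $(r,i')$ cannot share a regular bin with a locker of site $(r,i)$ when $i'<i$, since their values have sum at least $1-M\eps_1>0$. The sites $(r,1),\dots,(r,i)$ have equally many parcels and lockers. At most $2D$ of these parcels lie outside local bins, and at most $2K$ lie in local $XYZ$ bins. The others occupy lockers of these sites. Consequently, all but at most $2K+2D$ lockers of $(r,i)$ lie in a regular bin with a parcel of $(r,i)$.

The \emph{hosts} of a site are its lockers and the $H$ items of its outlets. Each site has as many hosts as tokens, and a regular bin contains a token exactly when it contains a host. A token of a site $u'<u$ has value at least $2M\eps_u$. By~\eqref{locker}, it does not fit with a parcel and a locker of site $u$. Nor does it fit in a proper bin of an outlet of $u$. So at most $2U(K+D)+D\Lambda_Q$ regular bins have a token from an earlier site than their host.

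It follows that, for each $u$, all but at most $E'$ tokens of the sites $1,\dots,u$ lie in regular bins with hosts of these sites. Since the numbers of tokens and hosts agree, at most $E'$ hosts of site $u$ lie in a regular bin with a token of a later site.

Call a host of $u=(r,i)$ \emph{relieved} if it lies in a regular bin with a token of value at most $\eps_u$. This token is a light token of $u$ or comes from a later site. So the number of relieved hosts is at most $E'$ plus the number of light tokens of $u$.

A lane that is always open contributes $M$ light tokens. So does a lane controlled by $\ell$. But by~\eqref{light}, its outlet has at least $M-p_\ell M-(Q+1)E$ proper bins with a heavy signal, and the hosts in these bins are relieved. Let $v$ be the variable of cell $r$, and put $F=(1-p_v)F_{I^0}+p_vF_{I^1}$. Exactly $K-F_{I^b}(i)$ lanes are open in state $b$. So the number of lanes that are always open, plus the sum of $p_\ell$ over the controlled lanes, equals $K-F(i)$. Subtracting the relieved $H$ items, we find that the number of relieved lockers of $u$ is at most
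\begin{equation}\label{relieved}
M(K-F(i))+K(Q+1)E+E'\ \le\ M\bigl(K-F(i)+1\bigr).
\end{equation}

\subsubsection*{Step 4: The Test}

Let $I'$ be the instance with one item of size $s_i$ for each parcel of $(r,i)$ that lies in a local $XYZ$ bin, for $1\le i\le m$. We bound its profile from below and its optimum from above.

Fix $i$. By~\eqref{relieved}, there is an $h\in\{0,\dots,M-1\}$ such that at most $K-F(i)+1$ lockers of $(r,i)$ with index $h+1$ are relieved. Call a parcel or locker of cell $r$ \emph{large} if it belongs to a site $(r,i')$ with $i'<i$, or belongs to $(r,i)$ and has index at most $h$. There are exactly $K$ more large parcels than large lockers.

Suppose a large parcel shares a local bin with a locker that is not large. By the first sentence of Step 3, both belong to $(r,i)$. Tokens have positive values, so~\eqref{locker} shows that the locker has index $h+1$ and is relieved. Using Step 2, the number of large parcels in local $XYZ$ bins is therefore at least $K-(K-F(i)+1)-2D$. Since $i$ was arbitrary,
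\begin{equation}\label{prof}
F_{I'}\ge F-(2D+1)\mathbf 1 .
\end{equation}

A local $XYZ$ bin has a start $x$ and an end $y$ with $x\le y$. If it holds a parcel of $(r,i)$, then $y-x\ge s_i-1/2$, and so $y-x\ge s_i$ by integrality. Associate the interval $[x,y)$ with the bin. For every point $t\in[0,C)$, the cell has exactly $n$ more starts at most $t$ than ends at most $t$. At most $2D$ ends lie outside local bins, so at most $n+2D$ of the intervals contain $t$.

The intervals can thus be split greedily into $n+2D$ families of pairwise disjoint intervals. Each family has total length at most $C$, and hence $\OPT(I')\le n+2D$. Together with~\eqref{prof} and~\eqref{shift}, this gives $\opt(F)\le n+4D+1$, which is (b). \qed

\section{Proof of Theorems \ref{three} and \ref{kperm}}

Rulers play the part of the lanes. The many links between them accumulate a polynomial error, but averaging over a long block removes it.

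\begin{lemma}\label{ruler}
Let $\chi$ be a coloring with $|\chi(S)|\le g\le n$ for all prefixes $S$ of $\Pi$. Then there are numbers $p_\ell\in[-1,1]$, with $p_{-\ell}=-p_\ell$, such that every ruler for $\ell$ satisfies
$$|\chi(z_1\cdots z_t)-tp_\ell|\le4g+1\qquad(0\le t\le\rho).$$
\end{lemma}

We first deduce the theorems. If the splitting instance is satisfiable, color each element by the value of its literal. Each permutation is a concatenation of pairs and quadruples of sum $0$, so the discrepancy is at most $2$.

Conversely, suppose the tests have strength $h$, and $\chi$ attains discrepancy $g$ with $10g+2<h$. As $h\le n$, Lemma~\ref{ruler} applies. Every interval of a permutation has $\chi$-sum at most $2g$ in absolute value.

Consider the copy of a test made for the literal $v$. Let $S$ be a prefix of its $j$th permutation, with $t^+$ elements of sign $+1$ and $t^-$ of sign $-1$. Then $S$ forms an interval of $\Pi$ together with the first $t^+$ marks of a ruler for $-v$ and the first $t^-$ marks of a ruler for $v$. Hence
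$$|\chi(S)-p_v\,\sigma(S)|\le2g+2(4g+1)<h .$$
This holds for all tests and all their prefixes, so $|p_v|>1/2$.

For a tuple $(v_1,\dots,v_4)$, the marks of its four rulers form an interval. Therefore
$$|p_{v_1}+\dots+p_{v_4}|\le\frac{2g+4(4g+1)}{\rho}<\frac12 .$$
If three of the four numbers had the same sign, the left side would exceed $3/2-1$. So the signs of the numbers $p_v$ satisfy the splitting instance.

Thus an unsatisfiable instance gives discrepancy at least $(h-2)/10$. Theorem~\ref{kperm} follows by using the list of Lemma~\ref{permtests} as advice. For Theorem~\ref{three}, round $n$ up to a power $3^d$, and use the single test of Lemma~\ref{nntest}. It has strength $d/6=\Omega(\log N)$ and needs no advice. \qed

\subsection{Proof of Lemma \ref{ruler}}

Let $p_v=\chi(a^0)/L$, where $a^0$ belongs to the first ruler for $v$. Two blocks that are interleaved in \eqref{w2}, in \eqref{w3} or in a link carry opposite literals, and their $\chi$-sums cancel to within $2g$. These relations connect all blocks carrying $v$ or $-v$. So every block carrying a literal $\ell$ has $\chi$-sum within $2nR$ of $Lp_\ell$.

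Fix a ruler for $\ell$, and let $1\le t\le\rho$ and $tL\le y<(t+1)L$. The first $y+t$ pairs of~\eqref{w1} consist of the first $y$ elements of $a^0a^1\cdots a^\rho$, the first $t$ marks, and the first $y+t$ elements of $b$. The first $y$ pairs of~\eqref{w2} consist of the same $y$ elements and the first $y$ elements of $b$. Both sets are intervals. Subtracting their sums gives
$$|\chi(z_1\cdots z_t)+\chi(b_{y+1}\cdots b_{y+t})|\le4g .$$

Now average over the $L$ values of $y$. For fixed $i\le t$, the elements $b_{y+i}$ run through the block $b^t$ shifted by $i-1$ places. Their sum is within $2nR+2\rho$ of $-Lp_\ell$. So the average of $\chi(b_{y+1}\cdots b_{y+t})$ is within $\rho(2nR+2\rho)/L=1$ of $-tp_\ell$. \qed

\section{Discussion}

Theorem~\ref{main} leaves the order of $\gap(n)$ open, but any answer now carries over to algorithms. For example, suppose $\gap(n)=\Omega(\log^\alpha n)$. Then error $o(\log^\alpha n)$ is impossible in polynomial time unless $\mathrm{NP}\subseteq\mathrm{P/poly}$. Conversely, a polynomial-time algorithm with error $o(\log n)$, by whatever technique, would imply under the same assumption that $\gap(n)=o(\log n)$ along a subsequence.

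The result has three limitations. First, the reduction is non-uniform, because we do not know how to construct the worst instances. The advice is used only for the tests, so any efficiently constructible list of tests gives NP-hardness, as in Theorem~\ref{three}. Second, the sizes in $J$ have polynomially many bits, so we do not obtain hardness for sizes written in unary. Third, the matching upper bound concerns the number of bins. Our lower bound applies equally to algorithms that output a packing, but we do not know whether a packing with $\OPT+O(\gap(n^{O(1)}))$ bins can always be found in polynomial time.

\end{document}
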